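# The de Rham decomposition theorem for RCD spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an RCD(K,N) space with a parallel splitting of its tangent module is the quotient of a product of two RCD spaces by a discrete group. The ranks are arbitrary, both factors may be singular and collapsed, and the factors satisfy the optimal curvature-dimension bounds. In particular, de Rham's theorem holds for non-collapsed limits of Einstein manifolds and for singular Kähler–Einstein spaces of any sign, although their regular parts are incomplete.

## 1. Introduction

Splitting theorems turn analytic information into a product structure. For RCD spaces the basic result is Gigli's splitting theorem [G1], followed by the rigidity theorems of [DG] and [C+]. Gigli and Marconi [GM] unified these: a function with unit gradient and suitable Hessian and Laplacian makes the space a warped product over ℝ. Ketterer [Ke] sharpened the curvature bounds for the fibre. Gigli and Rigoni [GR] used parallel vector fields to recognize flat tori.

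In all these results, the factor that splits off is one-dimensional or flat, and it is produced by flows of globally defined vector fields. The general product theorem of Riemannian geometry is de Rham's [dR]: a parallel splitting of the tangent bundle of a complete manifold comes from a product decomposition of the universal cover. Here there need be no distinguished function or vector field.

Foertsch and Lytchak [FL] extended the *uniqueness* of product decompositions to finite-dimensional geodesic spaces. To my knowledge, the *existence* statement was not known for RCD spaces, even for limits of Einstein manifolds. We prove it here.

Throughout, $(X,d,m)$ is an RCD(K,N) space with full support and $1<N<\infty$. Its tangent module has constant dimension $n$ [BS]. We identify vector fields with 1-forms.

**Definition.** A *parallel splitting* is a pair of non-zero pointwise orthogonal projections $P_1,P_2$ of $L^2(TX)$, with $P_1+P_2=\mathrm{Id}$, that commute with the Hodge Laplacian of [G2].

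On a complete weighted manifold $(M,g,e^{-V}\mathrm{vol})$, this means that $\nabla P_i=0$ and $\operatorname{Hess}V(P_1\cdot,P_2\cdot)=0$. These are exactly the conditions for the metric and the measure to split locally. They play the roles of the Hessian and Laplacian hypotheses in [GM].

**Theorem A.** *Let $P_1,P_2$ be a parallel splitting of $X$. Then the $P_i$ have constant ranks $n_i$, and there exist*

- *an $\mathrm{RCD}(K,N-n_2)$ space $(X_1,d_{X_1},m_1)$ and an $\mathrm{RCD}(K,N-n_1)$ space $(X_2,d_{X_2},m_2)$, whose product is $\mathrm{RCD}(K,N)$;*
- *a discrete group $G\subset \mathrm{Iso}(X_1)\times \mathrm{Iso}(X_2)$ preserving $m_1\otimes m_2$;*
- *a map $\Phi:X_1\times X_2\to X$ inducing an isometry $(X_1\times X_2)/G\cong X$.*

*On the open conull set where $G$ acts freely, $\Phi$ is a local isomorphism of metric measure spaces onto an open conull subset of $X$. It identifies $P_i$ with the projection onto $TX_i$.*

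Fixed points must be allowed: the cone $\mathbb R^2/\pm1$ is simply connected but is not a product. The condition $\nabla P_i=0$ alone does not suffice, as a Euclidean disc shows. Unweighted products of manifolds show that the dimension bounds are optimal. We do not treat warped products.

**Corollary B.** *Suppose that an open set $M\subset X$ is locally isomorphic to a smooth Riemannian manifold with its volume measure, and that $X\setminus M$ has zero capacity. Then every non-trivial holonomy-invariant orthogonal decomposition $TM=E_1\oplus E_2$ is a parallel splitting of $X$. Moreover, $\Phi^{-1}(M)\to M$ is a connected covering with group $G$. In particular, if $M$ is simply connected, then $X=X_1\times X_2$.*

This applies to non-collapsed limits of Einstein manifolds with bounded Einstein constants, whose singular sets have codimension at least four [CN]. By recent work of Guo, Song and Sturm [GSS], it also applies in complex geometry.

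**Corollary C.** *Let $X$ be a compact normal Kähler space with klt singularities. Let $\omega$ be a Kähler–Einstein metric with bounded potentials in a Kähler class, with any Einstein constant. Suppose that $TX_{\rm reg}$ has a non-trivial parallel orthogonal decomposition into complex subbundles. Then $X_1,X_2$ are normal klt complex spaces, and $G$ and $\Phi$ are holomorphic. The map $\Phi$ is unramified over $X_{\rm reg}$. If $X_{\rm reg}$ is simply connected, then $X$ is biholomorphically isometric to $X_1\times X_2$.*

Product decompositions were previously obtained through algebraic integrability of foliations, in the Calabi–Yau case [Dr, GGK, HP, BGL] and in the Fano case [DGP]. Fu, Guo, Song and Wang [FGSW] split off flat factors metrically, using [GM]. Corollary C gives a metric proof for arbitrary factors, and it appears to be new for negative Einstein constant.

**Method.** The projections define two commuting heat flows (§3). Their short-time behaviour gives two families of leaves in which parallelograms can be completed (§4). A blow-up argument shows that the families are transverse on an open set (§5). The core of the proof is a purely metric decomposition theorem (§6), in which non-branching of geodesics replaces uniqueness for ODEs. Finally we split the measure (§7).

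Completing rectangles is a classical approach to de Rham's theorem; see [BH]. Section 4 adapts Kuwada's duality [Ku], and the blow-up in §5 is in the spirit of [MN].

## 2. Tools

Put $\kappa=\max(-K,0)$. We use the following known results.

**(T1) Calculus** [G2, §3]. Test functions are the bounded Lipschitz $f\in D(\Delta)$ with $\Delta f\in W^{1,2}$. Test fields are finite sums of fields $g\nabla f$ with $f,g$ test functions. The Hodge Laplacian is the generator of the form
$$\mathcal E(V,W)=\int\big(\langle dV,dW\rangle+\operatorname{div}V\operatorname{div}W\big)\,dm$$
on the closure $H$ of the test fields. Its semigroup sends $\nabla f$ to $\nabla e^{t\Delta}f$.

The space $H$ contains $\nabla D(\Delta)$ and is stable under multiplication by test functions. Each $V\in H$ has an $L^2$ covariant derivative, compatible with the metric, which we regard as the endomorphism $Z\mapsto\nabla_ZV$.

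There is a symmetric measure-valued bilinear form $\mathbf{Ric}$ on $H$, linear over test functions, such that
$$\mathbf{Ric}(V,W)(X)=\mathcal E(V,W)-\int\nabla V:\nabla W\,dm=\int\big(\operatorname{div}V\operatorname{div}W-\operatorname{tr}(\nabla V\circ\nabla W)\big)dm.\tag{1}$$
The second equality is a pointwise identity for test fields. Han [Ha, §4] proved
$$\mathbf{Ric}(V,V)\ge\Big(K|V|^2+\frac{(\operatorname{div}V-\operatorname{tr}\nabla V)^2}{N-n}\Big)m.\tag{2}$$
If $N=n$, then $\operatorname{div}V=\operatorname{tr}\nabla V$ and the fraction is omitted.

**(T2) Bakry–Émery criterion** [AGS, EKS, CM]. Consider a strongly local Dirichlet form with a carré du champ. Suppose its intrinsic distance is complete, induces the topology, and has at most exponential volume growth. Suppose also that functions with bounded carré du champ are continuous. Then the weak Bochner inequality BE(K,N) implies that the space is RCD(K,N), with the given form as its energy.

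On an RCD space, the measure $\mathbf\Gamma_2(f)$ of a test function has non-negative singular part [Sa]. Thus, to verify BE(K,N) on such a space, it suffices to bound the density $\gamma_2(f)$ of this measure.

**(T3) Heat kernel** [JLZ]. For $0<\theta\le1$ and $t\le1$, with $C=C(K,N,\theta)$,
$$C^{-1}e^{-d^2(x,y)/(4-\theta)t}\le m(B(x,\sqrt t))\,p_t(x,y)\le Ce^{-d^2(x,y)/(4+\theta)t}.$$
In particular, the kernel has mass at most $Ce^{-r^2/5t}$ outside $B(x,r)$.

**(T4) Geometry.** RCD(K,N) spaces are proper, geodesic and non-branching [De]. An a.e. gradient bound on an open set gives the corresponding local Lipschitz bound. Optimal geodesic plans between absolutely continuous measures are unique, and the curvature-dimension inequality for densities holds along almost every geodesic [GRS]. Products of RCD spaces are RCD, and their Sobolev calculus is the product calculus [AGS, EKS].

**(T5) Limits.** Normalized pointed RCD(K,N) spaces form a compact class. Along a convergent sequence, locally uniformly convergent equi-Lipschitz functions converge strongly in $W^{1,2}_{loc}$ if their Laplacians are uniformly bounded, and the Laplacians converge weakly. Distance functions also converge strongly. Scalar products of gradients of strongly convergent sequences converge strongly in $L^1_{loc}$ [AH].

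If an RCD(0,N) space carries $l$ harmonic functions with orthonormal gradients, these are the Euclidean coordinates of a splitting $\mathbb R^l\times Z$ [G1, ABS, GM].

**Lemma 2.1.** *Let $p\ne q$ be points of a non-branching geodesic space. The bisector $\{w:d(p,w)=d(q,w)\}$ has empty interior. In an RCD(K,N) space it has measure zero.*

*Proof.* Suppose that $w,w'$ lie in the bisector and that $w'$ is an interior point of a geodesic from $w$ to $p$. The segment $ww'$ then also extends to a geodesic to $q$, which contradicts non-branching. This proves the first claim.

Suppose a compact subset $E$ of the bisector has positive measure. Contract $E$ slightly towards $p$. By the measure contraction property, the resulting set has measure at least $(1-o(1))m(E)$. It lies in a neighbourhood of $E$ of measure $(1+o(1))m(E)$, so it meets $E$. This gives the same contradiction. ∎

The fixed set of a non-trivial isometry lies in a bisector, so the lemma applies to it too.

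## 3. Two commuting heat flows

Fix a parallel splitting. Commutation with the Hodge Laplacian is equivalent to
$$P_iH\subset H,\qquad \mathcal E(P_1H,P_2H)=0.$$

**Lemma 3.1.** *For $V,W\in H$ we have $\nabla(P_iV)=P_i\nabla V$ and $\mathbf{Ric}(P_1V,P_2W)=0$.*

*Proof.* Let $V\in P_1H$, $W\in P_2H$, and let $\varphi$ be a test function. Use (1) and differentiate $\langle V,W\rangle=0$ to get
$$0=\mathcal E(\varphi V,W)-\mathcal E(V,\varphi W)=-2\int\langle\nabla_{\nabla\varphi}V,W\rangle\,dm.$$
By density, $P_2\nabla V=0$. Similarly $P_1\nabla W=0$, and the first claim follows. Now $\nabla(\varphi V):\nabla W=0$, so (1) gives $\int\varphi\,d\mathbf{Ric}(V,W)=0$. ∎

Put
$$\Gamma_i(f,g)=\langle P_i\nabla f,\nabla g\rangle,\qquad \Gamma_i(f)=\Gamma_i(f,f),\qquad \Delta_if=\operatorname{div}(P_i\nabla f).$$
On $D(\Delta)$, the operators $\Delta_i$ are symmetric and non-positive, and their sum is $\Delta$. They commute with $e^{t\Delta}$ and satisfy
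$$\|\Delta_if\|_2^2\le\mathcal E(P_i\nabla f,P_i\nabla f)\le\|\Delta f\|_2^2.$$
Thus $\Delta_1(1-\Delta)^{-1}$ is a bounded self-adjoint operator commuting with $\Delta$. Hence $\Delta_1,\Delta_2$ have a joint spectral resolution.

For $\sigma=(\sigma_1,\sigma_2)\in[0,\infty)^2$ define
$$\Gamma^\sigma=\sigma_1\Gamma_1+\sigma_2\Gamma_2,\qquad \Delta^\sigma=\sigma_1\Delta_1+\sigma_2\Delta_2,\qquad h_\sigma=e^{\Delta^\sigma}.$$
Then $h_{\sigma+\tau}=h_\sigma h_\tau$, and $\sigma\mapsto h_\sigma$ is strongly continuous on $L^2$ and on $W^{1,2}$.

If $\sigma_1,\sigma_2>0$, the operator $\Delta^\sigma$ has domain $D(\Delta)$ and generates the Dirichlet form $\int\Gamma^\sigma dm$ on $W^{1,2}$. Its intrinsic distance $d_\sigma$ is bi-Lipschitz equivalent to $d$. We write $X_\sigma=(X,d_\sigma,m)$. By continuity, every $h_\sigma$, including those with some $\sigma_i=0$, is a symmetric Markov operator.

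**Proposition 3.2.** *For $\sigma\in(0,\infty)^2$, the space $X_\sigma$ is $\mathrm{RCD}(-\kappa\max_i\sigma_i,N)$, with Laplacian $\Delta^\sigma$. For all $\sigma\in[0,\infty)^2$ and $f\in W^{1,2}$,*
$$|P_j\nabla h_\sigma f|\le e^{2\kappa\sigma_j}\,h_\sigma|P_j\nabla f|.\tag{3}$$

*Proof.* Let $f,\varphi$ be test functions and let $A=\operatorname{Hess}f$. By Lemma 3.1, $\nabla(P_i\nabla f)=P_iA$ and $\nabla\Gamma_j(f)=2AP_j\nabla f$. Insert $V=P_i\nabla f$ and $W=\varphi P_j\nabla f$ into (1). This gives
$$-\int\Big(\tfrac12\Gamma_i(\varphi,\Gamma_j(f))+\varphi\,\Gamma_j(f,\Delta_if)\Big)dm=\int\varphi|P_iAP_j|^2dm+\delta_{ij}\int\varphi\,d\mathbf{Ric}(P_j\nabla f,P_j\nabla f).\tag{4}$$

Let $\sigma_1,\sigma_2>0$, and put $S=\sum_i\sqrt{\sigma_i}P_i$ and $V=S^2\nabla f$. Multiply (4) by $\sigma_i\sigma_j$ and sum. The right side becomes
$$\int\varphi|SAS|^2dm+\int\varphi\,d\mathbf{Ric}(V,V).$$
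We have $\operatorname{tr}\nabla V=\operatorname{tr}SAS$ and $\operatorname{div}V=\Delta^\sigma f$. By (2) and Cauchy–Schwarz, for $\varphi\ge0$ this expression is at least
$$\int\varphi\Big(\frac{(\Delta^\sigma f)^2}{N}-\kappa\max_i\sigma_i\,\Gamma^\sigma(f)\Big)dm.$$

Heat regularization extends the resulting inequality to $0\le\varphi\in W^{1,2}\cap L^\infty$. If also $\Delta^\sigma\varphi\in L^2\cap L^\infty$, integrate the first term by parts. The inequality is then continuous in $f\in D((1-\Delta)^{3/2})$, where test functions are dense. This is the weak Bochner inequality, so (T2) gives the first claim.

For (3), by continuity it suffices to take $f$ a test function and $\sigma_1,\sigma_2>0$. By the first claim, the functions $f_r=h_{r\sigma}f$, $0\le r\le1$, are uniformly Lipschitz test functions. Put $u=\Gamma_j(f_r)$ and $A=\operatorname{Hess}f_r$. Multiplying (4) by $\sigma_i$ and summing over $i$ gives, weakly,
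$$(\partial_r-\Delta^\sigma)u\le-2|SAP_j|^2+2\kappa\sigma_ju.$$
Also $\Gamma^\sigma(u)\le4|SAP_j|^2u$. Hence $v=\sqrt{u+\varepsilon^2}-\varepsilon$ satisfies
$$(\partial_r-\Delta^\sigma)v\le\frac{\kappa\sigma_ju}{\sqrt{u+\varepsilon^2}}\le2\kappa\sigma_jv.$$
Test against $h_{(1-r)\sigma}\varphi$ with $\varphi\ge0$, integrate in $r$, and let $\varepsilon\to0$. ∎

## 4. The leaves

The distance $d_\sigma$ decreases in $\sigma$, and $d_{\lambda\sigma}=\lambda^{-1/2}d_\sigma$. Define extended distances
$$d_1=\sup_{t>0}d_{(1,t)},\qquad d_2=\sup_{s>0}d_{(s,1)}.$$
The *$i$-leaf* through $x$ is $L_i(x)=\{y:d_i(x,y)<\infty\}$, equipped with $d_i$. Its closed balls are denoted $B_i(x,r)$.

**Proposition 4.1.** *The following properties hold.*

**(A1)** *The extended distances $d_i\ge d$ are lower semicontinuous. Every leaf is proper, geodesic and non-branching.*

**(A2)** *If $x'\in L_1(x)$ and $y\in L_2(x)$, there is $y'$ with*
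$$d_1(y,y')\le d_1(x,x'),\qquad d_2(x',y')\le d_2(x,y).$$

**(A3)** *$d^2(x,y)=\min_z\big(d_1^2(x,z)+d_2^2(z,y)\big)$.*

*More generally,*
$$d_{(s,t)}^2(x,y)=\min_z\Big(\frac{d_1^2(x,z)}s+\frac{d_2^2(z,y)}t\Big).\tag{5}$$

*Proof.* **(A1).** Lower semicontinuity is clear. It implies that $B_1(x,r)$ is $d$-compact and $d_1$-complete.

Consider a finite subset of this ball with mutual $d_1$-distances greater than $\varepsilon$. It has the same property for $d_{(1,t)}$ when $t$ is small. Bishop–Gromov in $X_{(1,t)}$ bounds its cardinality independently of $t$. Thus the ball is $d_1$-compact.

A limit of $d_{(1,t)}$-midpoints as $t\to0$ is a $d_1$-midpoint, so the leaf is geodesic. Finally, $L_1(x)$ embeds isometrically in a pointed limit of $(X_{(1,t)},x)$ as $t\to0$. That limit is RCD, hence non-branching. The same arguments apply to $d_2$.

**(A3).** By (T3), the kernel of $h_{\varepsilon\sigma}$ satisfies $-4\varepsilon\log p_{\varepsilon\sigma}\to d_\sigma^2$ locally uniformly. Apply Laplace's method to $h_{\varepsilon(\sigma+\tau)}=h_{\varepsilon\sigma}h_{\varepsilon\tau}$, using (T3) for the tails. We obtain
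$$d_{\sigma+\tau}^2(x,y)=\min_z\big(d_\sigma^2(x,z)+d_\tau^2(z,y)\big).$$
Take $\sigma=(s,\delta)$ and $\tau=(\delta,t)$, and let $\delta\downarrow0$. Monotonicity and properness give (5).

**(A2).** Fix $\sigma,\tau\in(0,1]^2$. Put $h=h_{\varepsilon\sigma}$, $c=e^{2\kappa\varepsilon}$ and $\ell=d_\tau(x,y)$. By (3) and Minkowski's inequality,
$$\Gamma^\tau(hf)^{1/2}\le c\,h\big(\Gamma^\tau(f)^{1/2}\big).$$
Let $\psi$ be $C^1$ and non-increasing, equal to 1 on $(-\infty,\eta]$ and to 0 on $[2\eta,\infty)$. Set
$$f_r=\psi\big(d_\tau(x',\cdot)-c\ell r\big),\qquad g_r=|\psi'|\big(d_\tau(x',\cdot)-c\ell r\big).$$
The function $hg_r$ is continuous. Therefore the $d_\tau$-slope of $hf_r$ is everywhere at most $c\,hg_r$, while $\partial_rhf_r=c\ell\,hg_r$. If $\beta:[0,1]\to X$ is a $d_\tau$-geodesic from $x$ to $y$, it follows that $r\mapsto hf_r(\beta_r)$ is non-decreasing. Thus
$$h\big(x,B_{d_\tau}(x',\eta)\big)\le h\big(y,B_{d_\tau}(x',c\ell+2\eta)\big).$$

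Let $\varepsilon\to0$, using (T3), and then let $\eta\to0$. We obtain a point $y'$ with
$$d_\sigma(y,y')\le d_\sigma(x,x'),\qquad d_\tau(x',y')\le d_\tau(x,y).$$
Now take $\sigma=(1,\delta)$ and $\tau=(\delta,1)$. Any limit of these points as $\delta\downarrow0$ satisfies (A2). ∎

Write $h^1_s=h_{(s,0)}$ and $h^2_s=h_{(0,s)}$.

**Lemma 4.2.** *For $i=1,2$ the following hold.*

1. *If $f$ is Lipschitz and $|P_i\nabla f|\le\eta$ a.e. on an open set $U$, then $f$ is $\eta$-Lipschitz along $d_i$-geodesics contained in $U$.*
2. *For $s\le1$, the operator $h^i_s$ has a weakly continuous Markov kernel, with $h^i_s(x,X\setminus B_i(x,r))\le Ce^{-r^2/5s}$.*
3. *Let $f$ be Lipschitz with bounded support. If $f$ is constant on $B_i(x,r)$ for every $x$ in an open set $U$, then $P_i\nabla f=0$ a.e. on $U$.*

*Proof.* Take $i=1$.

(1) On $U$ we have $\Gamma^{(1,t)}(f)\le\eta^2+t\operatorname{Lip}(f)^2$. Apply (T4) in $X_{(1,t)}$, use $d_{(1,t)}\le d_1$, and let $t\to0$.

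(2) Let $f$ be Lipschitz with bounded support. By (3), the functions $h_{(s,t)}f$ are equi-Lipschitz as $t\to0$, so they converge locally uniformly to $h^1_sf$. The kernels are tight by (T3), hence converge weakly. For $t/s\le\delta\le1$, (T3) bounds their mass on the open set $\{d_{(1,\delta)}(x,\cdot)>r\}$ by $Ce^{-r^2/5s}$. Let $t\to0$ and then $\delta\to0$.

(3) By (2), $h_s^1f-f=o(s)$ uniformly on $U$. Thus $\int\Gamma_1(f,\varphi)\,dm=0$ for $\varphi\in\mathrm{Lip}_c(U)$, and the same holds for $f^2$. Conclude using $\varphi\Gamma_1(f)=\Gamma_1(f,\varphi f)-\frac12\Gamma_1(f^2,\varphi)$. ∎

## 5. Transversality

Let $E_\varepsilon$ be the set of points $x$ for which no $y\ne x$ satisfies both $d_1(x,y)<\varepsilon$ and $d_2(x,y)<\varepsilon$. Its complement is $\sigma$-compact. Put
$$X_0=\bigcup_{\varepsilon>0}\operatorname{int}E_\varepsilon.$$

**Proposition 5.1.** *The open set $X_0$ has full measure.*

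We first pass from integral gradient bounds to bounds along an individual leaf.

**Lemma 5.2.** *Let $\sigma_k=(s_k,t_k)\in(0,1]^2$. Let $f_k$ be uniformly $d_{\sigma_k}$-Lipschitz on $B_{d_{\sigma_k}}(x,4)$, with $f_k(x)=0$. Suppose that the average of $s_k\Gamma_1(f_k)$ over this ball tends to zero. If $d_1(x,y_k)\le\sqrt{s_k}$, then $f_k(y_k)\to0$. The symmetric statement holds for $d_2$.*

*Proof.* All balls refer to $d_{\sigma_k}$. Cut off $f_k$ between radii 3 and 4, obtaining uniformly Lipschitz functions $g_k$. By (T3), $|h_{\varepsilon\sigma_k}g_k-g_k|\le C\sqrt\varepsilon$. For fixed $\varepsilon$, (3) and (T3) give
$$\sqrt{s_k}\,|P_1\nabla h_{\varepsilon\sigma_k}g_k|\le o(1)+Ce^{-1/5\varepsilon}\quad\text{on }B(x,2).$$
A $d_1$-geodesic from $x$ to $y_k$ stays in $B(x,1)$. Lemma 4.2(1) now gives $\limsup|f_k(y_k)|\le C\sqrt\varepsilon+Ce^{-1/5\varepsilon}$. Let $\varepsilon\to0$. ∎

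*Proof of Proposition 5.1.*

**Step 1: choice of a point.** Choose a countable dense set $\mathcal U\subset W^{1,2}$ of Lipschitz functions $u\in D(\Delta)$ with $\Delta_1u,\Delta_2u$ bounded. Such functions are obtained by averaging $h_\sigma f$ against a smooth compactly supported weight in $\sigma\in(0,\infty)^2$, with $f$ Lipschitz of bounded support.

Consider the countable family of bounded functions consisting of $\operatorname{rank}P_i$ and $\Gamma_i(u,u')$, for $u,u'\in\mathcal U$. Almost every $x$ has the following properties:

- the gradients of the functions in $\mathcal U$ span the tangent fibre at $x$;
- $x$ is a Lebesgue point of each function $F$ in the family;
- each such $F$ satisfies
$$\lim_{s\to0}\ \limsup_{t\to0}\ h_{(s,t)}\big(|F-F(x)|\big)(x)=0\qquad(s,t\in4^{-\mathbb N}),\tag{6}$$
and the same with the order of limits reversed.

To see (6), localize $F$ to a ball. Stein's a.e. convergence theorem for symmetric Markov semigroups [St] applies to $h^1$ and $h^2$. Apply it successively to the functions $|F-q|-|q|\in L^2$, $q\in\mathbb Q$, and let $q\to F(x)$.

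**Step 2: such an $x$ belongs to some $E_\varepsilon$.** Suppose not. By symmetry, there are points $y_k\ne x$ with $d_2(x,y_k)\le d_1(x,y_k)\to0$. Choose $s_k\in4^{-\mathbb N}$ such that
$$\tfrac12\sqrt{s_k}<d_1(x,y_k)\le\sqrt{s_k}.$$
Let $l=\operatorname{rank}P_1(x)$. Choose $u=(u^1,\dots,u^l)$ in the linear span of $\mathcal U$ so that the gradients at $x$ form an orthonormal basis of the range of $P_1(x)$. Put $v_k=(u-u(x))/\sqrt{s_k}$.

The averages of $\Gamma_2(u^j)$ on small balls about $x$ tend to zero. Lemma 5.2 for $d_2$, with parameters $(s_k,s_k)$, therefore gives
$$v_k(y_k)\to0.\tag{7}$$

Now choose $\sigma_k=(s_k,t_k)$ with $t_k/s_k\to0$. Take $t_k$ so small that $d_{\sigma_k}(x,y_k)\ge\frac12$, and that $h_{\sigma_k}(|F-F(x)|)(x)\to0$ for the finitely many relevant $F$. By (T3), the averages of $|F-F(x)|$ on $d_{\sigma_k}$-balls about $x$ of fixed radius tend to zero.

A subsequence of the normalized spaces $(X_{\sigma_k},x)$ converges to an RCD(0,N) space. The maps $v_k$ are uniformly Lipschitz on these spaces. Also $\Delta^{\sigma_k}v_k\to0$ uniformly, and $\Gamma^{\sigma_k}(v_k^i,v_k^j)\to\delta_{ij}$ in the mean. By (T5), the limit is $\mathbb R^l\times Z$, with base point $(0,z_0)$, and $v_k$ converges to the Euclidean projection.

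The functions
$$f_k=d_{\sigma_k}^2(x,\cdot)-|v_k|^2$$
converge strongly to $d_Z^2(z_0,\cdot)$. Consequently
$$\sqrt{s_k}\,\Gamma_1(f_k,u^j)=\Gamma^{\sigma_k}(f_k,v_k^j)+O\big(\sqrt{t_k/s_k}\big)\longrightarrow0$$
in the mean on the ball of radius 4.

Outside a subset of relative measure $o(1)$, the fields $P_1\nabla u^j$ form a basis of the range of $P_1$ with Gram matrix at least $\frac12\mathrm{Id}$. Hence the bounded functions $s_k\Gamma_1(f_k)$ tend to zero in the mean. Lemma 5.2 gives $f_k(y_k)\to0$. But (7) gives $f_k(y_k)\ge\frac14-o(1)$, a contradiction.

**Step 3: openness.** We show that if $B(x,\varepsilon)\cap E_{10\varepsilon}$ has positive measure, then $B(x,\varepsilon)\subset E_\varepsilon$. Together with Step 2, this proves the proposition.

Let $p\in B(x,\varepsilon)$, and suppose $d_1(p,q),d_2(p,q)<\varepsilon$. Take $w\in B(x,\varepsilon)\cap E_{10\varepsilon}$. Both $p$ and $q$ are within $3\varepsilon$ of $w$. By (A3), choose $z$ with
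$$d^2(p,w)=d_1^2(p,z)+d_2^2(z,w).$$
By (A2), there is $z'$ with $d_1(q,z')\le d_1(p,z)$ and $d_2(z,z')<\varepsilon$. Then $d_1(z,z')<7\varepsilon$.

Apply (A2) again, at $z$. This gives $w'$ with $d_1(w,w')<7\varepsilon$ and $d_2(z',w')\le d_2(z,w)$. Then also $d_2(w,w')<7\varepsilon$, so $w'=w$. By (A3), $d(q,w)\le d(p,w)$.

The reverse inequality follows in the same way. The bisector of $p,q$ thus has positive measure, and $p=q$ by Lemma 2.1. ∎

## 6. A metric decomposition theorem

This section uses no measure and no curvature bound.

**Theorem 6.1.** *Let $(X,d)$ be a proper metric space with extended distances $d_1,d_2$ satisfying (A1)–(A3). Suppose $X_0\neq\emptyset$. Then there are a 1-leaf $L$, a 2-leaf $T$, a discrete group $G\subset\mathrm{Iso}(L)\times\mathrm{Iso}(T)$ acting faithfully on each factor, and a map $\Phi:L\times T\to X$ inducing an isometry $(L\times T)/G\cong X$. Moreover,*
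$$\Phi\big(B_1(p,r)\times\{b\}\big)=B_1(\Phi(p,b),r),\qquad \Phi\big(\{p\}\times B_2(b,r)\big)=B_2(\Phi(p,b),r),\tag{8}$$
*and points of $\Phi^{-1}(X_0)$ have trivial stabilizer.*

### 6.1. Principal points

Let $S^1_{R,\varepsilon}$ be the set of points $x$ for which there are no distinct $p,q$ with
$$d_1(x,p)<R,\qquad d_1(x,q)<R,\qquad d_2(p,q)<\varepsilon.$$
This set is closed. Indeed, by (A3) and (A2), such a pair for $x$ can be moved to the 1-leaf of any nearby point $x'$, with $d_2$-displacement at most $d(x,x')$. The strict inequalities and distinctness persist.

Put $\Omega^1_R=\bigcup_\varepsilon\operatorname{int}S^1_{R,\varepsilon}$. Call $x$ *1-principal* if it belongs to $\Omega_R^1$ for every $R$. Define $S^2_{R,\varepsilon}$ and 2-principal points symmetrically. Call a point *principal* if it is both 1-principal and 2-principal.

**Lemma 6.2.** *For all $x$, $R$ and $i$, there is $\varepsilon>0$ with $x\in S^i_{R,\varepsilon}$. Principal points are dense. The 1-principal points form a union of 1-leaves and are dense in every 2-leaf, and symmetrically.*

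*Proof.* Suppose first that $L_1(x)$ meets $X_0$. After enlarging $R$, the ball $B_1(x,R)$ contains a non-empty open subset $U$ of the leaf with $U\subset E_\eta$. Since $B_1(x,3R)$ is $d_1$-compact, there is $\varepsilon<\eta$ such that $d<\varepsilon$ implies $d_1<\eta$ on this ball.

Let $p,q\in B_1(x,R)$ satisfy $d_2(p,q)<\varepsilon$, and let $w\in U$. By (A2), there is $w'$ with $d_1(q,w')\le d_1(p,w)$ and $d_2(w,w')<\varepsilon$. Then $d_1(w,w')<\eta$, so $w'=w$. By symmetry, $U$ lies in the bisector of $p,q$ in the leaf. Hence $p=q$, and $x\in S^1_{R,\varepsilon}$.

By Baire's theorem, $X_0$ contains a principal point $x_0$.

Next let $x$ be 1-principal and $x'\in L_1(x)$. By (A3) and (A2), every point near $x'$ is within $d_1$-distance $d_1(x,x')+1$ of a point near $x$. Thus $x'$ is 1-principal. Also, every $i$-principal point lies in $X_0$.

In particular $L_2(x_0)\subset X_0$. Every 1-leaf meets $L_2(x_0)$, by (A3). So the first argument applies to every $x$, and likewise for $i=2$. Baire's theorem gives density of principal points. Finally, (A3) shows that the 1-leaf of a principal point near $b$ meets $L_2(b)$ at small $d_2$-distance from $b$. ∎

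Fix a principal point $x_0$, and put $L=L_1(x_0)$ and $T=L_2(x_0)$. Every point of $T$ is 2-principal.

### 6.2. Transports and projections

An *$R$-transport* from $b$ to $b'$, where $0<R\le\infty$, is a surjective isometry $\phi:B_1(b,R)\to B_1(b',R)$ with $\phi(b)=b'$ and finite *displacement* $\sup_pd_2(p,\phi p)$. For $R=\infty$ the balls are the whole leaves. Inverses and compositions of transports are transports.

**Uniqueness.** *If $b$ is 2-principal, there is at most one $R$-transport from $b$ to $b'$.*

Indeed, let $\phi,\psi$ have displacement less than $C$. All points $p$ near $b$ lie in one set $S^2_{C,\varepsilon}$, and $d_1(\phi p,\psi p)\le2d_1(b,p)$. Thus $\phi=\psi$ near $b$. For arbitrary $p$, the points $\phi p$ and $\psi p$ then have equal distances to all points of the leaf near $b'$. Lemma 2.1 gives $\phi p=\psi p$.

**Projections.** Fix $R<\infty$. Suppose that $y\in S^1_{100R,\varepsilon}$ and $\delta=d_2(b,y)<\varepsilon/2$. For $p\in B_1(b,50R)$, there is a unique point $\pi_b(p)$ with
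$$d_1(y,\pi_bp)<100R,\qquad d_2(p,\pi_bp)\le\delta.$$
Existence is (A2), and $\pi_b(b)=y$. Further applications of (A2) and of uniqueness give two properties.

- $\pi_b$ is 1-Lipschitz for $d_1$ on $B_1(b,25R)$.
- *Lifting.* If $p\in B_1(b,25R)$ and $d_1(\pi_bp,z)\le25R$, there is $q$ with $\pi_bq=z$ and $d_1(p,q)\le d_1(\pi_bp,z)$.

Consequently,
$$\text{if $\pi_b$ is injective on $B_1(b,3R)$, it restricts to an $R$-transport from $b$ to $y$.}\tag{9}$$
To see this, take $p,q\in B_1(b,R)$ and lift $\pi_bq$ starting at $p$. The lift lies in $B_1(b,3R)$, so it equals $q$. Surjectivity follows by lifting from $b$.

Put $\Omega=T\cap\Omega^1_{100R}$. This set is open and dense in $T$. If $y\in\Omega$, the injectivity in (9) holds for every $b\in T$ sufficiently near $y$.

### 6.3. Crossing singular leaves

The complement of $\Omega$ may disconnect $T$. The next lemma is the key step.

**Lemma 6.3.** *Let $W\subset T$ be open and connected. Suppose that $W\cap\Omega$ is the disjoint union of non-empty open sets $\Omega_+$ and $\Omega_-$. Then there are $R$-transports of arbitrarily small displacement from points of $\Omega_+$ to points of $\Omega_-$.*

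*Proof.* The set $\Sigma=W\cap\overline{\Omega_+}\cap\overline{\Omega_-}$ is non-empty, locally compact and disjoint from $\Omega$. Its complement in $W$ is the disjoint union of the open sets $O_\pm=W\setminus\overline{\Omega_\mp}$.

Apply Baire's theorem to $\Sigma$, using Lemma 6.2. We obtain $y\in\Sigma$ and $\varepsilon>0$ such that, for all sufficiently small $r<\varepsilon/6$,
$$B_2(y,2r)\subset W,\qquad \Sigma\cap B_2(y,2r)\subset S^1_{100R,\varepsilon}.$$
Let $b\in B_2(y,r)$ be 1-principal, and let $\pi=\pi_b$ be the projection to the leaf of $y$.

**Claim 1.** *The fibre $F=\pi^{-1}(y)\cap B_1(b,25R)$ has at most one point in each of $\Omega_+$ and $\Omega_-$, and no other points.*

Its points are 1-principal and lie in $B_2(y,r)$, so they belong to $W\cap\Omega$. Let $c,c'\in F$ and $w\in\Sigma\cap B_2(y,2r)$. By (A2), there is $w'$ with
$$d_1(w,w')\le50R,\qquad d_2(c',w')\le d_2(c,w).$$
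Then $d_2(w,w')\le6r<\varepsilon$, so $w'=w$. By symmetry, $d_2(c,w)=d_2(c',w)$.

Suppose $c,c'\in O_+$. Every geodesic from either point to $O_-\cap B_2(y,r)$ meets $\Sigma\cap B_2(y,2r)$. Hence $c,c'$ have equal distances to every point of $O_-\cap B_2(y,r)$. This set has non-empty interior, so $c=c'$ by Lemma 2.1. The same argument applies to $O_-$.

**Claim 2.** *For $z\in B_1(y,3R)$, there is an injection $c:\pi^{-1}(z)\cap B_1(b,20R)\to F$ with $d_1(p,c(p))\le3R$.*

We may assume that $\ell=d_1(z,y)>0$. The finitely many points of $F$ are 2-principal, and the fibres of $\pi$ have $d_2$-diameter at most $2r$. Hence there is $\eta\in(0,\ell)$ such that $\pi$ is injective on the $d_1$-ball of radius $\eta$ about each point of $F$.

Let $z'$ lie on a geodesic from $y$ to $z$, at distance $\eta$ from $y$. Starting at $p$, lift $z'$ to a point $p'$. Starting at $p'$, lift $y$ to a point $c(p)\in F$. Since $\pi$ is 1-Lipschitz, $p'$ lies at distance $\eta$ along a geodesic of length $\ell$ from $c(p)$ to $p$.

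If $c(p)=c(q)$, the choice of $\eta$ gives $p'=q'$. Non-branching then gives $p=q$. This proves the claim.

There are now two cases.

*Case 1: $\pi_b$ is injective on $B_1(b,3R)$ for every 1-principal $b\in B_2(y,r)$.* Choose such points $b_\pm\in\Omega_\pm$. By (9), $\pi_{b_-}^{-1}\circ\pi_{b_+}$ is a transport of displacement at most $2r$.

*Case 2: injectivity fails for some such $b$.* By the claims, $F=\{b,b'\}$, where $d_1(b,b')\le6R$ and the two points lie in different sets $\Omega_\pm$. Put
$$\Lambda=B_1(b,3R)\cup B_1(b',3R)=\pi^{-1}\big(B_1(y,3R)\big)\cap B_1(b,20R).$$
The fibres of $\pi|_\Lambda$ have at most two points. Lifts of points of $B_1(y,3R)$, starting in $\Lambda$, remain in $\Lambda$. Let $\iota:\Lambda\to\Lambda$ exchange the points of each two-point fibre and fix the other points.

For each $p\in\Lambda$ and all $q\in\Lambda$ near $p$, we claim that
$$d_1(\iota p,\iota q)\le d_1(p,q).$$
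If $\iota p=p$, lift $\pi p$ starting at $\iota q$; the lift must be $p$. If $\iota p\ne p$, lift $\pi q$ starting at $\iota p$. When $2d_1(p,q)<d_1(p,\iota p)$, this lift cannot be $q$, so it is $\iota q$.

Thus the involution $\iota$ preserves lengths of curves in $\Lambda$. Geodesics between points of $B_1(b,R)$ stay in $\Lambda$, and likewise for $b'$. Therefore $\iota$ restricts to an $R$-transport from $b$ to $b'$. Its displacement is at most $2r$. ∎

### 6.4. Construction of Φ

Let $y\in T$, and choose $\varepsilon$ with $y\in S^1_{100R,\varepsilon}$. Let $W_y$ be the open $d_2$-ball of radius $\varepsilon/4$ about $y$. For $b,b'\in W_y\cap\Omega$, write $b\sim b'$ if there is an $R$-transport $\phi$ from $b$ to $b'$ with $\pi_{b'}\circ\phi=\pi_b$. The projections here are to the leaf of $y$.

This is an equivalence relation. Since $y\in S^1_{100R,\varepsilon}$, any transport of displacement less than $\varepsilon/2$ satisfies the required identity. By (9), the classes are open. By Lemma 6.3, there is only one class.

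Since $T$ is connected and $\Omega$ is dense, every $b\in\Omega$ admits a unique $R$-transport $\phi_b$ from $x_0$. For arbitrary $y\in T$, define
$$\phi_y=\pi_b\circ\phi_b,\qquad b\in W_y\cap\Omega.$$
This does not depend on $b$, and it agrees with the previous definition on $\Omega$. It is 1-Lipschitz for $d_1$, and
$$\sup_p d_2(\phi_yp,\phi_bp)\le d_2(y,b).\tag{10}$$
Initially (10) holds for $b\in W_y\cap\Omega$. For any $y'\in W_y$, apply it at both $y$ and $y'$, with $b\in\Omega$ tending to $y'$. This extends it to all of $W_y$. Subdividing geodesics then extends it to all pairs in $T$.

For 1-principal $b$, uniqueness shows that the maps constructed for different $R$ agree. By (10), they agree for every $b$. We have therefore defined
$$\Phi:L\times T\to X,\qquad \Phi(p,b)=\phi_b(p).$$
It is 1-Lipschitz in $p$ for $d_1$ and in $b$ for $d_2$. It satisfies $\Phi(p,x_0)=p$ and $\Phi(x_0,b)=b$. For 1-principal $b$, the map $\Phi(\cdot,b)$ is an $\infty$-transport onto $L_1(b)$.

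We claim that, symmetrically, $f=\Phi(p,\cdot)$ is an isometry from $T$ onto $L_2(p)$ whenever $p\in L$ is 2-principal. Repeat the construction with base point $p$, obtaining $\Phi':L\times L_2(p)\to X$. Put $g=\Phi'(x_0,\cdot)$.

For 1-principal $b$, both $\Phi(\cdot,b)$ and $\Phi'(\cdot,f(b))$ are $\infty$-transports from $p$ to $f(b)$. They coincide, and evaluation at $x_0$ gives $g(f(b))=b$. By density, $g\circ f=\mathrm{id}$. Interchanging the base points gives $f\circ g=\mathrm{id}$. Both maps are 1-Lipschitz, which proves the claim.

The identities (8) now hold for a dense set of $b$ and of $p$, respectively. They extend to all points by (A2) and compactness of balls.

### 6.5. The group

Let
$$G=\{g=(g_1,g_2)\in\mathrm{Iso}(L)\times\mathrm{Iso}(T):\Phi\circ g=\Phi\}.$$
This is a closed subgroup. It acts faithfully on each factor, because $\Phi(\cdot,x_0)$ and $\Phi(x_0,\cdot)$ are injective.

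For $g\in G$ we have
$$d_2(g_1x_0,x_0)=d_2\big(\Phi(g_1x_0,x_0),\Phi(g_1x_0,g_2x_0)\big)\le d_2(x_0,g_2x_0).$$
Since $x_0\in X_0$, an element $g$ close to the identity must satisfy $g_1x_0=x_0$. Then $g_2x_0=x_0$, and $g$ is the identity by the same injectivity. Thus $G$ is discrete, and it acts properly discontinuously.

Suppose that $\Phi(p,b)=\Phi(p',b')$ is principal. Then $p,p'$ are 2-principal and $b,b'$ are 1-principal. Define isometries
$$g_1=\Phi(\cdot,b')^{-1}\circ\Phi(\cdot,b),\qquad g_2=\Phi(p',\cdot)^{-1}\circ\Phi(p,\cdot).$$
If $c\in T$ is 1-principal, so is $g_2c$. The maps $\Phi(\cdot,c)$ and $\Phi(g_1\cdot,g_2c)$ are both $\infty$-transports from $p$ to $\Phi(p,c)$, so they coincide. By density, $(g_1,g_2)\in G$. Hence fibres over principal points are $G$-orbits.

By (A3), $\Phi$ is 1-Lipschitz for the product distance. By (A3) and (8), for every $\xi\in L\times T$ and $y\in X$, there is $\xi'\in\Phi^{-1}(y)$ at distance $d(\Phi\xi,y)$ from $\xi$. The induced surjection $(L\times T)/G\to X$ therefore preserves distances on the dense preimage of the principal points. It is thus an isometry.

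Finally, suppose $g\ne1$ fixes $(p,b)$. Choose $p'$ near $p$ with $g_1p'\ne p'$, and choose a 1-principal $b'$ near $b$. The points
$$\Phi(p',b')\quad\text{and}\quad\Phi(g_1p',b')=\Phi(p',g_2^{-1}b')$$
are distinct, and they are close in both $d_1$ and $d_2$. Hence $\Phi(p,b)\notin X_0$. This completes the proof of Theorem 6.1. ∎

## 7. Proof of Theorem A

Apply Theorem 6.1, and put $X_1=L$ and $X_2=T$. Neither is a point, by Lemma 4.2(3).

Let $Y\subset L\times T$ be the open set of points with trivial stabilizer. The map $\Phi|_Y$ is a locally isometric covering. Its image contains $X_0$, so it has full measure. Let $\tilde m$ be the $G$-invariant measure on $Y$ obtained by pulling back $m$ locally.

**Step 1: $\tilde m$ is locally a product.** Let $(a_0,b_0)\in Y$. Choose $r$ so small that $\Phi$ identifies the product of the $4r$-balls about $a_0$ and $b_0$ isometrically with a neighbourhood in $X$. By (8), small leaf balls in this chart are balls in the slices.

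Let $V_1,V_2$ be the open balls of radius $r/10$ about $a_0,b_0$. Write $\approx$ for equality up to $O(e^{-r^2/5s})$ as $s\to0$. For a Borel function $g:V_1\to[0,1]$, put
$$k_s^bg(a)=\int_{V_1\times\{b\}}g\;dh_s^1\big((a,b),\cdot\big),\qquad k_s=k_s^{b_0}.$$
We claim that
$$k_s^bg(a)\approx k_sg(a)\quad\text{uniformly in }a\in V_1,\ b\in V_2\text{ and }g.\tag{11}$$
This is a total variation estimate, so it suffices to consider $g\in\mathrm{Lip}_c(V_1)$. Let $\chi(b)$ be a Lipschitz cutoff, equal to 1 on the $r$-ball about $b_0$ and supported in the $2r$-ball.

By Lemma 4.2(3), $|P_2\nabla(g\chi)|$ is bounded independently of $g$, and it vanishes where $d_2(b,b_0)<r$. By (3) and Lemma 4.2(2),
$$|P_2\nabla h_s^1(g\chi)|\approx0,\qquad h_s^1(g\chi)(a,b)\approx k_s^bg(a)\qquad\text{on }V_1\times V_2.$$
Lemma 4.2(1) now gives (11).

Put $\mu=m(\cdot\times V_2)$. For a Borel set $B\subset V_2$, write $m(\cdot\times B)=\rho\mu$, with $0\le\rho\le1$. Use (11) and the symmetry of $h_s^1$, first on $V_1\times B$ and then on $V_1\times V_2$. For Borel sets $A,A'\subset V_1$, we get
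$$\int_{A'}\rho\,k_s1_A\,d\mu\approx\int_A\rho\,k_s1_{A'}\,d\mu\approx\int_{A'}k_s(\rho1_A)\,d\mu.$$
If $\rho$ is not a.e. constant, choose $A,A'$ of positive measure with $\inf_A\rho>\sup_{A'}\rho$. Then
$$\int_{A'}k_s1_A\,d\mu\approx0.\tag{12}$$

On the other hand, $e^{s\Delta}=h_s^1h_s^2$, so Lemma 4.2(2) gives
$$e^{s\Delta}1_{A\times V_2}(a,b_0)\le k_s1_A(a)+O(e^{-r^2/5s}).$$
Since $\operatorname{diam}(V_1\times V_2)^2\le2r^2/25$, the left side is at least $ce^{-2r^2/75s}$ by (T3). This contradicts (12). Hence $\rho$ is constant for every $B$, and $m$ is a product on $V_1\times V_2$.

**Step 2: measures on the factors.** Call a point of $L$ or $T$ *free* if no non-trivial element of $G$ fixes it. The group is countable, so free points are dense by Lemma 2.1 and Baire's theorem.

Let $b\in T$ be free. Then $L\times\{b\}\subset Y$. Cover a ball of $L$ by finitely many product charts with a common second factor. Their normalized second marginals agree on overlaps. We obtain a Radon measure $\mu^b$ on $L$, unique up to scale, with the following property: for each $R$, the measure $\tilde m$ is a product with first factor $\mu^b$ on some tube $B_1(x_0,R)\times B_2(b,\varepsilon)$.

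By (5) and (8), the metric space $X_{(1,t)}$ is the quotient of $L\times t^{-1/2}T$ by $G$. Since $b$ is free, the quotient map is isometric on any fixed ball about $(x_0,b)$ once $t$ is small. Let $t\to0$ along a subsequence. We obtain an $\mathrm{RCD}(-\kappa,N)$ limit of the form $(L\times Z,\mu^b\otimes\nu)$.

Its factor $(L,\mu^b)$ is also $\mathrm{RCD}(-\kappa,N)$. Indeed, tensor a Wasserstein geodesic in $L$ with a fixed normalized restriction of $\nu$. By (T4), this is the unique geodesic between its endpoints, when these are absolutely continuous. Its entropy differs from that in $L$ by a constant. Thus $L$ inherits the entropic curvature-dimension condition of [EKS]. It inherits infinitesimal Hilbertianity because, on both spaces, the minimal weak gradient of a Lipschitz function equals its slope [Ch].

**Step 3: the measure is globally a product.** Let $b,b'$ be free. For free $p\in L$, apply the tube argument in the other direction, to a tube containing $(p,b)$ and $(p,b')$. It shows that $\mu^b$ and $\mu^{b'}$ are proportional near $p$.

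Free points are conull for both measures, by Lemma 2.1. Therefore $\mu^{b'}=w\mu^b$, where $w$ is locally constant on an open conull set $O$.

To see that $w$ is constant, take two open balls on each of which it is constant. Consider the optimal geodesic plan between their normalized measures. Let $\rho_t,\rho'_t$ be the intermediate densities with respect to $\mu^b,\mu^{b'}$.

For almost every geodesic $\gamma$, the pointwise curvature-dimension inequality holds for both densities at all rational triples of times. Hence $\rho_t(\gamma_t)^{-1/N}$ and $\rho'_t(\gamma_t)^{-1/N}$ extend from rational times to positive locally semiconcave functions on $(0,1)$. In particular, $w(\gamma_t)=\rho_t(\gamma_t)/\rho_t'(\gamma_t)$ extends to a locally Lipschitz function.

This extension is locally constant on $\{t:\gamma_t\in O\}$, which has full measure by Fubini's theorem. So it is constant, and $w$ takes the same value on the two balls.

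Thus all the $\mu^b$ are multiples of one measure $m_1$. Define $m_2$ symmetrically. Every product chart meets free slices in both directions, so $\tilde m$ is a locally constant multiple of $m_1\otimes m_2$ on $Y$. The union of the free slices is connected, dense and conull. Hence $Y$ is connected and conull, and after normalization $\tilde m=m_1\otimes m_2$.

**Step 4: the projections and the optimal constants.** In a product chart, Lemma 4.2(3) shows that $P_2$ annihilates gradients of functions on $L$, and $P_1$ annihilates gradients of functions on $T$. These gradients generate the tangent module. Therefore $P_i$ is the projection onto $TX_i$. Its rank $n_i$ is the constant dimension of the tangent module of $X_i$.

The product $L\times T$ is $\mathrm{RCD}(-\kappa,2N)$, and it is locally isomorphic to $X$ on the open conull set $Y$. Use test cutoffs and (2). Every local test function $f$ on the product satisfies, almost everywhere,
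$$\gamma_2(f)\ge K|\nabla f|^2+|\operatorname{Hess}f|^2+\frac{(\Delta f-\operatorname{tr}\operatorname{Hess}f)^2}{N-n}.$$
The right side is at least $K|\nabla f|^2+(\Delta f)^2/N$. By (T2), the product is RCD(K,N).

If $f$ is the pullback of a test function on $L$, its Hessian has rank at most $n_1$, by Lemma 3.1. The right side is then at least
$$K|\nabla f|^2+\frac{(\Delta f)^2}{n_1+N-n}.$$
By (T2), $L$ is $\mathrm{RCD}(K,N-n_2)$. The argument for $T$ is the same. ∎

## 8. Proofs of the corollaries

*Proof of Corollary B.* Smooth compactly supported vector fields on $M$ are test fields. They are dense in $H$. Indeed, a test field is bounded, so multiplying it by capacity cutoffs and by cutoffs at infinity changes it arbitrarily little in the Hodge norm. The result can then be smoothed inside $M$.

The projections onto $E_1,E_2$ preserve smooth compactly supported fields. By the Weitzenböck formula and the local product structure of $M$, their ranges are $\mathcal E$-orthogonal. By density, they form a parallel splitting.

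Let $(y_1,y_2)$ be local product coordinates on $M$. By Lemma 4.2(1), $y_2$ is constant along short $d_1$-geodesics, and $y_1$ is constant along short $d_2$-geodesics. Thus $M\subset X_0$, and $\Phi^{-1}(M)\subset Y$.

The set $Y$ is connected, and a closed set of zero capacity cannot disconnect it: the indicator of a component would be locally Sobolev with zero gradient. Hence $\Phi^{-1}(M)\to M$ is a connected covering with group $G$. ∎

*Proof of Corollary C.* By [GSS, §§1–2], the metric completion of $(X_{\rm reg},\omega)$ is an RCD space homeomorphic to $X$. Its metric regular set is $M=X_{\rm reg}$, and the complement has zero capacity. So Corollary B applies.

Let $M_i\subset X_i$ be the projection of $\Phi^{-1}(M)$. In the coordinates of the preceding proof, $\Phi(p,b)=(y_1(p),y_2(b))$. Thus $M_i$ is an open dense smooth Riemannian manifold. The description of the metric regular set gives
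$$\Phi^{-1}(M)=Y\cap(M_1\times M_2).$$
A free slice through smooth points gives $M_i$ a parallel complex structure $J_i$. The pulled-back complex structure and $J_1\oplus J_2$ are parallel on the connected set $\Phi^{-1}(M)$. They agree where the two slices meet, so they agree everywhere.

Let $\mathcal O_{X_1}$ be the sheaf of continuous functions that are holomorphic on $M_1$. Given $p\in X_1$, choose a free $b\in M_2$ and a chart $U_1\times U_2\subset Y$ about $(p,b)$, with $U_2\subset M_2$. Through $\Phi$, this chart is an open subset of the normal space $X$. Its regular part is $(U_1\cap M_1)\times U_2$.

By normality, the projection to $U_2$ is holomorphic. Likewise, the pullback of any holomorphic function on $U_1\cap M_1$ extends holomorphically across the singular set, and this remains true after shrinking $U_1$. Therefore $\mathcal O_{X_1}$ is the structure sheaf of the reduced analytic fibre $U_1\times\{b\}$, and this fibre is normal.

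The map from the chart to the analytic product is a holomorphic homeomorphism of normal spaces, hence a biholomorphism. Since $U_2$ is smooth and $X$ is klt, $X_1$ is klt. The same applies to $X_2$.

The group $G$ preserves $J_1\oplus J_2$, so it acts holomorphically. Finally, $\Phi$ is continuous, and it is holomorphic on $Y$, whose complement is a nowhere dense analytic set. By normality, $\Phi$ is holomorphic everywhere. The remaining assertions follow from Corollary B. ∎
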